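\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\tz}{\tilde{z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[L-shaped configurations in the integers]{A doubly logarithmic bound for subsets of $[N]\times[N]$ without L-shaped configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

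\begin{document}

\begin{abstract}
We prove that a subset of $[N]\times[N]$ with no configuration $(x,y),(x,y+t),(x,y+2t),(x+t,y)$, $t>0$, has density $\ll(\log\log N)^{-c}$ for an absolute constant $c>0$. The same holds for every four-point configuration in $\Z^d$ with three collinear points. This is a common extension of Gowers's bound for four-term progressions and Shkredov's bound for corners.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\Z^d$ be finite, and write $[N]:=\{1,\dots,N\}$. By the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FK}, a subset of $[N]^d$ that avoids every homothetic copy $a+tX$, $t>0$, has density $o(1)$. Gowers has asked for a \emph{reasonable} bound in this theorem, meaning one that saves a fixed iterated logarithm. The standard for such results was set by two theorems that save a power of $\log\log N$: that of Gowers~\cite{Gowers} for arithmetic progressions, and that of Shkredov~\cite{Shkredov} for the corners $(x,y),(x,y+t),(x+t,y)$. Both have since been much improved; see~\cite{GT3,LSS2,OpenAI} for progressions and~\cite{JLLOS} for corners.

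Far less is known about configurations that have four points and are not contained in a line. Peluse~\cite{Peluse} obtained the first reasonable bound for one of them, the \emph{L-shaped configuration}
\begin{equation}\label{L}
(x,y),\ (x,y+t),\ (x,y+2t),\ (x+t,y).
\end{equation}
She worked in the model setting $\F_p^n\times\F_p^n$, and saved an $m$-fold iterated logarithm, with $m$ estimated to be in the trillions. She suggested that her method should carry over to the integers with a smaller $m$. We do not know of a published reasonable bound over the integers for~\eqref{L}, or for any other non-collinear set $X$ of four points.

We show that, over the integers, two logarithms are enough.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that every $S\subset[N]\times[N]$ containing no configuration~\eqref{L} with $t>0$ satisfies
\[
|S|\ll\frac{N^2}{(\log\log N)^c}.
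\]
\end{theorem}

An L-shaped configuration contains a corner, and its image under $(x,y)\mapsto y-x$ is a four-term progression. Theorem~\ref{main} therefore contains, up to the value of $c$, both Shkredov's theorem and the four-term case of Gowers's. The particular shape~\eqref{L} plays no role in the proof.

\begin{theorem}\label{general}
There is an absolute constant $c>0$ with the following property. Let $X\subset\Z^d$ consist of four points, at least three of which are collinear. If $S\subset[N]^d$ contains no set $a+tX$ with $t>0$, then $|S|\ll_X N^d/(\log\log N)^c$.
\end{theorem}

Our proof is not a translation of the one in~\cite{Peluse}. The main difference is that we never make the auxiliary sets of the density increment argument uniform. We show instead that each is close in $L^1$ to an extremely uniform weight, and this can be arranged with exponentially fewer passages to subprogressions. The only deep inputs are two results of Leng, Sah, and Sawhney~\cite{LSS1,LSS2}, quoted in Theorem~\ref{LSS}.

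The method has clear limits. It does not give the quasipolynomial bound that one might expect in view of~\cite{JLLOS,OpenAI}, and it says nothing about Graham's conjecture~\cite{Graham} on axis-aligned squares. For recent qualitative progress on the norm controlling squares, see~\cite{Ziegler}. Nor do we treat L-shapes with a longer leg, for which the Fourier analysis in Lemma~\ref{localfourier} would have to be replaced by a higher order argument with polynomial bounds.

Section~\ref{outline} describes the proof and states its five main steps. Section~\ref{prelims} collects preliminaries. The five steps are carried out in Sections~\ref{pseudo}--\ref{inverse}, and Section~\ref{iteration} puts them together.

\section{Outline of the proof of Theorem~\ref{general}}\label{outline}

We begin with notation. Sets are identified with their indicator functions, $\E$ denotes an average, $e(\theta):=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. For $f:\Z\to\mathbb{C}$ we put $\widehat f(\theta):=\sum_nf(n)e(-\theta n)$. Convolutions and $\ell^p$-norms on $\Z$ use counting measure. The \emph{Wiener norm} of $f$ is $\|\widehat f\|_{L^1(\R/\Z)}$, and it is submultiplicative.

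Fix distinct integers $a_1=0,a_2,a_3$, on which implied constants may depend. Call $S\subset\Z^2$ \emph{free} if it contains no configuration
\begin{equation}\label{config}
p_0=(x+t,y),\qquad p_j=(x,y+a_jt)\quad(j=1,2,3)
\end{equation}
with $t\neq0$. Almost all of our work goes into bounding the density of a free subset of $Q:=[N]^2$. Set
\[
\ell_0(x,y):=x,\qquad\ell_j(x,y):=y+a_jx\quad(j=1,2,3),
\]
so that $\ell_j(p_j)=\ell_j(p_0)$ for $j=1,2,3$, and $\ell_0(p_1)=\ell_0(p_2)=\ell_0(p_3)$.

\subsection{A review of the finite field argument}

Following Shkredov, Peluse increases the density of $S$ relative to a structured set. Hers are cut out by conditions $\ell_i(p)\in A_i$, together with a condition that $y$ lie in an affine subspace depending on $x$. Between two increments, all of these sets are made Gowers uniform by an energy increment argument. The sets may be exponentially sparse in terms of the density $\delta$ of $S$, and the accuracy required is smaller still. So the energy increment takes at least exponentially many steps. Over the integers, each step would replace $N$ by a small power of $N$, and we can afford only $\delta^{-O(1)}$ such steps.

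\subsection{An outline of our argument}

We ask only that the density of each $A_i$ be nearly constant, in $L^1$, on every partition of $Q$ into large subgrids. This takes $\delta^{-O(1)}$ steps, in the spirit of the method of Heath-Brown and Szemer\'edi as developed in~\cite{GT2,LSS2}. The minimax theorem then gives a weight $\nu_i$, close in $L^1$ to the normalized indicator of $A_i$, that is uniform to exponentially small accuracy. This use of duality is modelled on the proofs of the dense model theorem in~\cite{Gowers10,RTTV}, although what we construct is a sparse model.

The subspaces of~\cite{Peluse} become Bohr sets, but we do not restrict $S$ to them. Each column is instead covered by a partition of unity into Bohr cells, and we track the energy of $S$ with respect to these cells, much as Green and Tao~\cite{GT3} do in one dimension. We then need no inverse theory for the way in which the frequencies vary with the column. It is enough to remove the frequencies shared by many columns, and a volume increment does this. Our smoothed Bohr sets are a variant of those of Green~\cite{Green}.

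If the count of configurations is still too small, we find a new frequency in each cell and split one of the $A_i$ in two. To make the resulting gain independent of the sparsity of the $A_i$, we use the densification technique of Conlon, Fox, and Zhao~\cite{CFZ}, which also inspired the relative sifting of~\cite{JLLOS}.

\subsection{Key intermediate results}

Let $\delta>0$ be sufficiently small in terms of $a_2$ and $a_3$, and set
\[
\ve:=\delta^{100},\quad R:=\lceil\delta^{-98}\rceil,\quad D:=e^{\delta^{-100}},\quad Z:=e^{\delta^{-101}},\quad\eta:=e^{-\delta^{-300}}.
\]
Also set $\kappa:=\exp(-\delta^{-C_0})$ and $N_*:=\exp(\kappa^{-2})$, where $C_0$ is a large absolute constant. A quantity is \emph{small} if it is $O(Z^{-c})$, and \emph{negligible} if it is $O(\eta^c)$, for an absolute $c>0$. A small quantity stays small when multiplied by $D^{O(1)}$. A negligible quantity is small, and stays negligible when multiplied by $Z^{O(R^2)}$.

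For a finite multiset $\Gamma\subset\R/\Z$ and $\lambda\geq2$, put
\[
\|t\|_\Gamma:=\sum_{\theta\in\Gamma}\|\theta t\|,\qquad d_\Gamma(t):=\frac{|t|}{N}+\|t\|_\Gamma,
\]
and let $\mu_{\Gamma,\lambda}$ be the probability measure on $\Z$ proportional to $\exp(-\lambda d_\Gamma(t))$. Define
\[
\vol_N(\Gamma,\lambda):=\sum_t\mu_{\emptyset,\lambda}(t)\exp(-\lambda\|t\|_\Gamma).
\]

\begin{definition}\label{state}
A \emph{state} of side $N$ and order $k$ consists of the following data.
\begin{enumerate}
\item Sets $A_0,\dots,A_3\subset\Z$ for which $T:=\{p\in Q:\ell_i(p)\in A_i\text{ for all }i\}$ is nonempty.
\item A free set $S\subset T$.
\item For each $x\in[N]$, a countable set $\cC_x$ of \emph{cells}. Each $z\in\cC_x$ carries a multiset $\Gamma_z$ of at most $k$ frequencies and a function $\Phi_z:\Z\to[0,1]$. We require $\sum_{z\in\cC_x}\Phi_z=1$ and
\begin{equation}\label{lip}
\Phi_z(y+t)\leq\exp\big(Z^{4k+1}d_{\Gamma_z}(t)\big)\Phi_z(y)\qquad(y,t\in\Z).
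\end{equation}
\end{enumerate}
\end{definition}

Given a state, we write $\lambda:=Z^{4k+2}$, $\mu_z:=\mu_{\Gamma_z,\lambda}$, $b:=\mu_{\emptyset,\lambda}$, and $\tau:=|T|/N^2$. Choose $p=(x,y)$ uniformly from $T$, and then $z\in\cC_x$ with probability $\Phi_z(y)$. Let $\sigma_z:=\PP(p\in S\mid z)$, with $\sigma_z:=0$ if $z$ has probability zero. The \emph{energy}, \emph{volume}, and \emph{potential} of the state are
\[
\cE:=\E\sigma_z^2,\qquad\cV:=\E\log\vol_N(\Gamma_z,\lambda),\qquad\Psi:=\cE+\delta^{100}\log\tau+\delta^{400}\cV.
\]
Note that $\Psi\leq\cE\leq1$. The state is \emph{admissible} if $k<R$, $N\geq N_*$, and $\Psi\geq\delta^2/2$. In that case $\cE\geq\delta^2/2$ and $\tau\geq1/D$.

A \emph{subgrid} of step $q$ and side $M$ is a translate of $q\cdot[M]^2$. A \emph{tiling} is a partition of $Q$ into subgrids with $qM\leq\eta N$, in which the subgrids of side less than $N^\kappa$, called \emph{debris}, cover at most $\eta N^2$ points. A set $Y\subset Q$ of density $\rho$ is \emph{regular} if, for every tiling,
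\[
\E_{p\in Q}|\rho(p)-\rho|\leq\ve\rho,
\]
where $\rho(p)$ is the density of $Y$ in the tile containing $p$. A state is \emph{regular} if $T$ and the four sets $Q\cap\ell_i^{-1}(A_i)$ are regular.

\begin{lemma}[Pseudorandomization]\label{regularize}
Let $J:=\lceil\delta^{-501}\rceil$. Given an admissible state with $N^{\kappa^J}\geq N_*$, there is a regular state of the same order, with side at least $N^{\kappa^J}$ and potential at least $\Psi-\delta^{700}$.
\end{lemma}

A \emph{model} is a function $\nu:\Z\to[0,2D]$ that equals $1$ outside an interval $I\subset[-O(N),O(N)]$ of length at least $N$ and satisfies $\|\nu-1\|_{U^{100}[I]}\leq\eta$. Here the Gowers norm on $I$ is normalized so that the function $1$ has norm $1$.

\begin{lemma}[Sparse models]\label{models}
For a regular admissible state, there are models $\nu_0,\dots,\nu_3$ such that $V:=\prod_{i=0}^3\nu_i\circ\ell_i$ satisfies $\E_{p\in Q}|V(p)-T(p)/\tau|\ll\ve$.
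\end{lemma}

Fix the window $I_*:=[-C_1N,C_1N]$, with $C_1=O(1)$ large, and put $\pi_z:=\E_{y\in I_*}\Phi_z(y)$. Thus $\sum_{z\in\cC_x}\pi_z=1$.

\begin{lemma}[Volume increment]\label{volume}
For an admissible state, one of the following holds.
\begin{enumerate}
\item There is a state of the same order, with side at least $N^\kappa$ and potential at least $\Psi+\delta^{601}$.
\item There are a set $\cG$ of cells with $\PP(z\notin\cG)\leq\ve$ and a probability measure $b'$ on $\Z$ such that
\begin{equation}\label{flat}
b\leq2\,b*b',\qquad\mu_z*b'\leq(1+2\ve)b\quad(z\in\cG),
\end{equation}
and, for all $v\in\ell^2(\Z)$,
\begin{equation}\label{mixing}
\E_{x\in[N]}\sum_{z\in\cC_x}\pi_z\|v*(\mu_z-\mu_z*b')\|_\infty\leq\eta^{1/3}N^{-1/2}\|v\|_2.
\end{equation}
\end{enumerate}
\end{lemma}

For the last two lemmas, suppose that the state is regular and admissible and that the second alternative of Lemma~\ref{volume} holds. Put $m_j:=\prod_{i\in\{1,2,3\}\setminus\{j\}}\nu_i\circ\ell_i$. For real functions $h_j(p,z)$ bounded by $1$, and with $p_0,\dots,p_3$ as in~\eqref{config}, define
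\[
\Lambda(h_1,h_2,h_3):=\E_{(x,y)\in Q}\sum_{z\in\cC_x\cap\cG}\Phi_z(y)\sum_t\mu_z(t)\,\nu_0(x)(SV)(p_0)\prod_{j=1}^3h_j(p_j,z)m_j(p_j).
\]
We regard $S(p)$ and $\sigma_z$ as functions of $(p,z)$.

\begin{lemma}[The main term]\label{lower}
We have $\Lambda(S,\sigma,\sigma)\geq\delta^6/100$.
\end{lemma}

\begin{lemma}[Energy increment]\label{energy}
Suppose that $|\Lambda(h_1,h_2,h_3)|\geq\delta^6/300$, where $h_j=S-\sigma$ for some $j$. Then there is a state of order $k+1$, with side at least $N^\kappa$ and potential at least $\Psi+\delta^{97}$.
\end{lemma}

\section{Additional preliminaries}\label{prelims}

\subsection{Smoothed Bohr sets}

It is immediate from the definition that
\begin{equation}\label{mulip}
\mu_{\Gamma,\lambda}(t+h)\leq e^{\lambda d_\Gamma(h)}\mu_{\Gamma,\lambda}(t).
\end{equation}

\begin{lemma}\label{kernel}
Let $|\Gamma|\leq2R$ and $Z^2\leq\lambda\leq Z^{4R+5}$, and write $\mu=\mu_{\Gamma,\lambda}$ and $b=\mu_{\emptyset,\lambda}$.
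\begin{enumerate}
\item We have $\lambda^{-|\Gamma|}\leq\vol_N(\Gamma,\lambda)\leq1$, $\widehat\mu\geq0$, and $\|\widehat\mu\|_1=\|\mu\|_\infty\leq\lambda^{|\Gamma|+1}/N$.
\item If $t$ has law $\mu$ and $C=O(1)$, then $\E\exp(C\lambda d_\Gamma(t)/Z)=1+O(Z^{-1/2})$. In particular, $\E|t|\ll Z^{-3/2}N$.
\item Let $qM\leq\eta N$, and let $b'$ be the law of $qt'$, where $t'$ has law proportional to $e^{-\lambda|t'|/M}$. Then $b\leq2\,b*b'$ and
\[
\mu*b'\leq\Big(\frac{\vol_M(q\Gamma,\lambda)}{\vol_N(\Gamma,\lambda)}+\eta^{1/2}\Big)b.
\]
In particular, $\vol_M(q\Gamma,\lambda)\geq(1-\eta^{1/2})\vol_N(\Gamma,\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n$th Fourier coefficient of $e^{-\lambda\|\theta\|}$ on $\R/\Z$ is
\[
\frac{2\lambda(1-(-1)^ne^{-\lambda/2})}{\lambda^2+4\pi^2n^2}.
\]
This is positive, and is at least $1/\lambda$ when $n=0$. So $P(t):=e^{-\lambda\|t\|_\Gamma}$ is the Fourier transform of a probability measure with an atom of mass at least $\lambda^{-|\Gamma|}$ at $0$. Also $\widehat b\geq0$ and $b(0)=\tanh(\lambda/2N)$. Since $\mu=bP/\vol_N(\Gamma,\lambda)$, part (1) follows.

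Next, we have
\[
\E e^{\lambda d_\Gamma(t)/2}\leq\frac{\coth(\lambda/4N)}{\vol_N(\Gamma,\lambda)\coth(\lambda/2N)}\leq2\lambda^{|\Gamma|}.
\]
By Jensen's inequality, the expectation in (2) is at most $(2\lambda^{|\Gamma|})^{2C/Z}$, which proves (2).

The same bound, with $\Gamma=\emptyset$ and $M$ in place of $N$, gives $\sum_hb'(h)e^{\lambda|h|/N}=1+O(\eta)$. Together with~\eqref{mulip}, this yields $b\leq2\,b*b'$ and
\[
\vol_N(\Gamma,\lambda)\,(\mu*b')(t)\leq b(t)\big((P*b')(t)+O(\eta)\big).
\]
The function $P*b'$ is positive definite, so it is at most $(P*b')(0)=\vol_M(q\Gamma,\lambda)$. This proves the second inequality in (3). Summing it over $t$ gives the third.
\end{proof}

We note two consequences for a state of order at most $R$. First, $|\cV|\ll\delta^{-297}$. Second,
\begin{equation}\label{sup}
\Phi_z(y)\leq Z^{O(R^2)}\pi_z\qquad(y\in I_*).
\end{equation}
Indeed, $I_*$ contains one of the intervals $y\pm[0,N]$. By~\eqref{lip} and Lemma~\ref{kernel}, the sum of $\Phi_z$ over this interval is at least $\Phi_z(y)\sum_{0\leq t\leq N}e^{-\lambda d_{\Gamma_z}(t)}\gg\Phi_z(y)/\mu_z(0)$.

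A state can be restricted to any subgrid that meets $T$. We identify the subgrid with $[M]^2$, pull back all the sets and all the $\Phi_z$, and replace $\Gamma_z$ by $q\Gamma_z$. Freeness is preserved, and so is~\eqref{lip} when $qM\leq N$. By convention, the restriction to a piece of debris has $\cV=0$.

\begin{lemma}\label{restrict}
Given a state of order at most $R$ and a tiling, choose a tile $Q'$ with probability $|T\cap Q'|/|T|$ and restrict to it. The restricted state satisfies $\E\cE'\geq\cE$, $\E\log\tau'\geq\log\tau$, and $\E\cV'\geq\cV-2\eta^{1/2}$.
\end{lemma}

\begin{proof}
We may take $Q'$ to be the tile containing the random point $p\in T$. The first two inequalities then follow from the convexity of $x^2$ and $x\log x$, and the third from Lemma~\ref{kernel}(3).
\end{proof}

\subsection{Removing models from averages}

All linear forms below have $O(1)$ variables and integer coefficients of size $O(1)$. A \emph{box} is a product of intervals of length $\gg N$ contained in $[-O(N),O(N)]$. We use the following form of the generalized von Neumann inequality.

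\begin{lemma}\label{gvn}
Let $\nu$ be a model, $\psi$ a nonzero linear form, and $B$ a box. Let $F_1,\dots,F_s$, $s\leq100$, be $1$-bounded functions. Suppose that each $F_l$ is invariant under translation by an integer vector $v_l=O(1)$ with $\psi(v_l)\neq0$. Then $\E_{n\in B}(\nu-1)(\psi(n))\prod_lF_l(n)$ is negligible.
\end{lemma}

\begin{proof}
We may assume $s=100$. Replace $n$ by $n+\sum_lh_lv_l$ and average over $h\in[H]^s$, at a cost of $O(DH/N)$. For fixed $n$, the $l$th factor does not depend on $h_l$. View $h$ as an element of $(\Z/N'\Z)^s$, where $N'\asymp N$ is a sufficiently large prime, and absorb the cutoff $h_l\in[H]$ into a factor other than the $l$th. After $s$ applications of the Cauchy--Schwarz inequality, the average over $h$ is at most $(N'/H)^s\|\nu-1\|_{U^s(\Z/N'\Z)}\leq(N'/H)^s\eta$. Take $H=\lceil\eta^{1/101}N\rceil$.
\end{proof}

The hypothesis on $F_l$ holds whenever $F_l$ is a function of a linear form that is not parallel to $\psi$.

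Call $M:\Z\to[0,D^{O(1)}]$ \emph{uniform} if $M-1$ is supported in $[-O(N),O(N)]$ and the quantity $N^{-1}\sup|\widehat{M-1}|$ is negligible. For uniform $M$ and any $f$,
\begin{equation}\label{wiener}
\Big|\sum_u(M(u)-1)f(u)\Big|\ll\eta^cN\|\widehat f\|_1.
\end{equation}
If $M$ is uniform, then so is $s\mapsto M(u+ns)$, for $u=O(N)$ and $0\neq n=O(1)$.

\begin{corollary}\label{uniform}
Let $\psi_1,\dots,\psi_r$, $r\leq5$, be pairwise nonparallel linear forms in variables $(u,\xi)$, each involving $u$. Let $M_\xi(u)$ be a product of models evaluated at these forms, with $\xi$ ranging over a box.
\begin{enumerate}
\item The function $M_\xi$ is uniform for all but a negligible proportion of $\xi$. In particular, every model is uniform.
\item If no $\psi_l$ is a multiple of $u$, then, for every $1$-bounded $g:\Z\to\R$, the quantity $N^{-1}\E_\xi\sup|\widehat{g(M_\xi-1)}|$ is negligible.
\end{enumerate}
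\end{corollary}

\begin{proof}
Take $g=1$ in case (1). By telescoping, it suffices to treat a function $\phi_\xi$ that is the product of $g$, one factor $(\nu-1)\circ\psi_l$, and some of the other factors of $M_\xi$. It is supported in $[-O(N),O(N)]$, so
\[
N^{-4}\sup|\widehat{\phi_\xi}|^4\ll N^{-3}\sum_{u,h,h'}\phi_\xi(u)\phi_\xi(u+h)\phi_\xi(u+h')\phi_\xi(u+h+h').
\]
No other form on the right is parallel to $\psi_l(u,\xi)$. The average over $\xi$ is therefore negligible by Lemma~\ref{gvn}. For (1), finish with Markov's inequality.
\end{proof}

\subsection{The inverse theorem}

The next statement combines the quasipolynomial inverse theorem~\cite[Theorem~1.2]{LSS1} with the decomposition into progressions in~\cite[Lemma~2.1]{LSS2}. The family $\mathcal N$ consists of the real and imaginary parts of the nilsequences in the inverse theorem, normalized to be $1$-bounded, together with their negatives.

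\begin{theorem}[Leng, Sah, and Sawhney]\label{LSS}
Let $0<\rho<1/10$. There is a number $W\leq\exp(\log^{O(1)}(1/\rho))$ such that every interval $I$ carries a family $\mathcal N$ of functions $I\to[-1,1]$ with the following properties.
\begin{enumerate}
\item If $f:I\to[-1,1]$ and $\|f\|_{U^{100}[I]}\geq\rho$, then $\E_IfF\geq1/W$ for some $F\in\mathcal N$.
\item Given $r$ members of $\mathcal N$, one can partition $I$ into at most $2|I|^{1-\kappa_0}$ arithmetic progressions, on each of which each of these functions varies by at most $W|I|^{-\kappa_0}$. Here $\kappa_0=(r\log(1/\rho))^{-O(1)}$.
\end{enumerate}
\end{theorem}

\section{Pseudorandomization}\label{pseudo}

\begin{proof}[Proof of Lemma~\ref{regularize}]
We follow a uniformly random point of $Q$ through a sequence of tilings. Stop if the current subgrid is debris, misses $T$, or carries a regular state. Otherwise, choose one of the five sets that is irregular there, apply a tiling that witnesses this, and pass to the tile containing the point. Stop in any case after $J$ steps.

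Fix one of the five sets $Y$. Let $\rho_n$ be its density in the subgrid reached after $n$ steps, and let $c_n$ be the number of these steps at which $Y$ was chosen. A nonnegative random variable $\xi$ of mean $1$ satisfies
\[
(\E|\xi-1|)^2\leq4\,\E(\sqrt\xi-1)^2=8(1-\E\sqrt\xi).
\]
Applying this to $\xi=\rho_{n+1}/\rho_n$ shows that $\sqrt{\rho_n}\,(1-\ve^2/8)^{-c_n}$ is a supermartingale. As $T\subset Y$, the density in $Q$ of the points of $T$ for which $c_J\geq J/5$ is at most
\[
\E\rho_J1_{c_J\geq J/5}\leq(1-\ve^2/8)^{J/5}\leq\eta.
\]
The debris has total density at most $J\eta$. Since $\tau\geq1/D$, all but a negligible proportion of $T$ ends in subgrids of side at least $N^{\kappa^J}$ that carry regular states.

Now choose the point uniformly from $T$. By Lemma~\ref{restrict}, the expected final potential is at least $\Psi-2J\eta^{1/2}$. Potentials never exceed $1$, so one of the regular states has potential at least $\Psi-\delta^{700}$.
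\end{proof}

To construct the models, we need to turn partitions of a line into tilings.

\begin{lemma}\label{strips}
Let $N\geq N_*$, and suppose that the interval $\ell_i(Q)$ is partitioned into at most $N^{1-8\kappa}$ progressions. Then there is a tiling in which $\ell_i$ maps each tile into one of the progressions.
\end{lemma}

\begin{proof}
Put $M:=\lceil N^\kappa\rceil$. Each progression $P$ of length at least $N^{4\kappa}$ has step $q\ll N^{1-4\kappa}$. Partition $\Z^2$ into subgrids of step $q$ and side $M$, and keep those contained in $Q\cap\ell_i^{-1}(P)$. Make every remaining point $p\in Q$ a tile by itself. For such a point, either $\ell_i(p)$ lies in a short progression, or $\ell_i(p)$ is among the first or last $O(M)$ terms of its progression, or $p$ is within $O(N^{1-3\kappa})$ of the boundary of $Q$. So there are $O(N^{2-3\kappa})\leq\eta N^2$ such points.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{models}]
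Fix $i$. Let $I:=\ell_i(Q)$, let $\tau_i\geq1/D$ be the density of $\ell_i^{-1}(A_i)$ in $Q$, and put $f_i:=A_i/\tau_i$. Let $\mathcal K$ be the compact convex set of $\nu:I\to[0,2D]$ satisfying
\begin{equation}\label{close}
\E_{p\in Q}|\nu-f_i|(\ell_i(p))\leq2\ve,\qquad\E_{p\in T}|\tau_i\nu(\ell_i(p))-1|\leq3\ve.
\end{equation}
Take $W$ and $\mathcal N$ from Theorem~\ref{LSS} with $\rho=\eta/2D$. We claim that, for each $F$ in the convex hull of $\mathcal N$, some $\nu\in\mathcal K$ has $\E_I(\nu-1)F\leq1/2W$. By the minimax theorem, a single $\nu_i\in\mathcal K$ then works for all $F$. Theorem~\ref{LSS}(1) shows that this $\nu_i$, extended by $1$ outside $I$, is a model.

To prove the claim, use random sampling to find an average $F'$ of $r=\lceil10DW\rceil^2$ members of $\mathcal N$ with $\E_I|F-F'|\leq1/10DW$. Apply Theorem~\ref{LSS}(2) to these members. If $C_0$ is large, then $\kappa_0\geq100\kappa$. Cut the resulting progressions along $\lceil N^{\kappa_0/2}\rceil$ intervals of nearly equal length. This gives $O(N^{1-\kappa_0/2})$ progressions, each of diameter $O(N^{1-\kappa_0/2})$.

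Let $\alpha_P$ be the mean of $f_i$ on the progression $P$, and define $\nu$ on $P$ by
\[
\nu:=\begin{cases}f_i/\alpha_P&\alpha_P\geq1,\\ f_i+1-\alpha_P&\alpha_P<1.\end{cases}
\]
Then $\nu$ has mean $1$ on every $P$, so
\[
\E_I(\nu-1)F\leq\frac1{5W}+2DW|I|^{-\kappa_0}\leq\frac1{2W}.
\]

It remains to check~\eqref{close}. Let $\alpha(p):=\alpha_P$ when $\ell_i(p)\in P$. The number of $p\in Q$ with $\ell_i(p)=n$ is an $O(1)$-Lipschitz function of $n\in I$, so it varies by $O(N^{1-\kappa_0/2})$ on each $P$. Also $\E_P|\nu-f_i|=|\alpha_P-1|$. Therefore both $\E_Q|\nu-f_i|\circ\ell_i$ and $\E_Q|\alpha-1|$ differ negligibly from
\[
N^{-2}\sum_P\Big|\sum_{p\in Q\cap\ell_i^{-1}(P)}(f_i(\ell_i(p))-1)\Big|.
\]
This is at most $\ve$, by the regularity of $\ell_i^{-1}(A_i)$ for the tiling of Lemma~\ref{strips}. On $T$ we have $|\tau_i\nu\circ\ell_i-1|\leq\min(1,|\alpha-1|)$. The right side is constant on tiles, so the regularity of $T$ bounds its mean over $T$ by $3\ve$. This proves the claim.

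Finally, put $V^-:=\prod_i\min(\nu_i,f_i)\circ\ell_i$. Then
\[
0\leq V-V^-\leq\sum_i|\nu_i-f_i|\circ\ell_i\prod_{i'\neq i}\nu_{i'}\circ\ell_{i'}.
\]
Lemma~\ref{gvn} and~\eqref{close} give $\E_Q(V-V^-)\ll\ve$ and $\E_QV^-=1+O(\ve)$. On the other hand, $V^-\leq T/\prod_i\tau_i$, and the second condition in~\eqref{close} gives $\E_QV^-\geq(1-12\ve)\tau/\prod_i\tau_i$. Hence $\prod_i\tau_i=(1+O(\ve))\tau$, and both $V$ and $T/\tau$ are within $O(\ve)$ of $V^-$ in $L^1$.
\end{proof}

\section{Removing popular frequencies}

\begin{proof}[Proof of Lemma~\ref{volume}]
Set
\[
\rho(\theta):=\E_{x\in[N]}\sum_{z\in\cC_x}\pi_z\widehat{\mu_z}(\theta).
\]
By Lemma~\ref{kernel}, $\rho$ takes values in $[0,1]$, is $N$-Lipschitz, and has integral at most $\lambda^{R}/N$. So a maximal $(\eta/N)$-separated subset of $\{\rho\geq\eta\}$ has at most $\eta^{-3}$ elements. Dirichlet's theorem, applied to these elements, gives $q\leq N^{1/2}$ such that $\|q\theta\|\ll N^{-\eta^3/2}$ whenever $\rho(\theta)\geq\eta$.

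Let $M:=\lceil N^\kappa\rceil$, and let $b'$ be as in Lemma~\ref{kernel}(3). We have $|1-\widehat{b'}(\theta)|\ll M\|q\theta\|$, and hence $\rho|1-\widehat{b'}|^2\leq4\eta$ everywhere. By Fourier inversion and the Cauchy--Schwarz inequality, the left side of~\eqref{mixing} is at most
\[
\int|\widehat v|\,\rho\,|1-\widehat{b'}|\leq\|v\|_2\Big(4\eta\int\rho\Big)^{1/2}.
\]
This proves~\eqref{mixing}.

Let $\cG$ be the set of cells with $\vol_M(q\Gamma_z,\lambda)\leq(1+\ve)\vol_N(\Gamma_z,\lambda)$. Then~\eqref{flat} follows from Lemma~\ref{kernel}(3). If $\PP(z\notin\cG)\leq\ve$, we have the second alternative.

Otherwise, tile $Q$ by subgrids of step $q$ and side $M$, leaving as singletons only points within $qM$ of the boundary. Restricting to a random tile, as in Lemma~\ref{restrict}, gives
\[
\E\cV'\geq\cV+\ve\log(1+\ve)-2\eta^{1/2}.
\]
Thus $\E\Psi'\geq\Psi+\delta^{600}/2$. Debris has negligible probability and $\Psi'\leq1$, so some tile of side $M$ gives the first alternative.
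\end{proof}

\section{The main term}

\begin{proof}[Proof of Lemma~\ref{lower}]
We first remove the factors $m_2(p_2)m_3(p_3)$ from $\Lambda(S,\sigma,\sigma)$. They are models evaluated at the pairwise nonparallel forms
\[
y+a_2t,\quad y+a_2t+a_3x,\quad y+a_3t,\quad y+a_3t+a_2x.
\]
Write the sum over $z\in\cC_x$ as an expectation, choosing one cell for each $x$ with probabilities $\pi_z$. The other factors are then functions of $(x,y)$, of $(x,t)$, or of $(x+t,y)$. They are bounded by $Z^{O(R^2)}$, by~\eqref{sup} and Lemma~\ref{kernel}, once we write $\sum_t\mu_z(t)$ as an average over $|t|\leq N$. In the variables $(x,y,t)$, they are invariant under $(0,0,1)$, $(0,1,0)$, and $(1,0,-1)$, respectively. None of the four forms vanishes on any of these vectors, so Lemma~\ref{gvn} applies.

Put $M_y(x):=\nu_0(x)m_1(x,y)$ and $v_y(x):=S(x,y)M_y(x)$. Up to a negligible error, $\Lambda(S,\sigma,\sigma)$ therefore equals
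\[
\E_{(x,y)\in Q}\,\nu_1(y)v_y(x)\sum_{z\in\cC_x\cap\cG}\Phi_z(y)\sigma_z^2\,(\mu_z*v_y)(x).
\]
By~\eqref{sup} and~\eqref{mixing}, we may replace $\mu_z$ by $\mu_z*b'$ with a negligible error.

For $z\in\cG$, the function $r_z:=(1+2\ve)b-\mu_z*b'$ is nonnegative, with sum $2\ve$ and Wiener norm at most $Z^{O(R^2)}/N$. By Corollary~\ref{uniform}, $M_y$ is uniform for all but a negligible proportion of $y$. For these $y$, \eqref{wiener} gives $r_z*v_y\leq r_z*M_y\leq3\ve$, and so
\[
\mu_z*b'*v_y\geq b*v_y-3\ve.
\]
Set $w_y(x):=v_y(x)\sum_{z\in\cC_x\cap\cG}\Phi_z(y)\sigma_z^2$ for $x\in[N]$, and $w_y(x):=0$ otherwise. Since $0\leq w_y\leq v_y$, we obtain
\[
\Lambda(S,\sigma,\sigma)\geq\E_{(x,y)\in Q}\,\nu_1(y)w_y(x)(b*w_y)(x)-O(\ve).
\]

The kernel $b$ is positive definite, and $1/3\leq b*1_{[N]}\leq1$ on $[N]$. The Cauchy--Schwarz inequality for the associated bilinear form gives $\E_xw_y(b*w_y)\geq\frac19(\E_xw_y)^2$. A second application, in $y$ with weight $\nu_1$, yields
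\[
\Lambda(S,\sigma,\sigma)\geq\frac1{10}\Big(\E_{(x,y)\in Q}(SV)(x,y)\sum_{z\in\cC_x\cap\cG}\Phi_z(y)\sigma_z^2\Big)^2-O(\ve).
\]
By Lemma~\ref{models} and the bound $\PP(z\notin\cG)\leq\ve$, the inner average is $\E\sigma_z^3+O(\ve)$. Since $\E\sigma_z^3\geq\cE^{3/2}\geq(\delta^2/2)^{3/2}$, the lemma follows.
\end{proof}

\section{Obtaining an energy increment}\label{inverse}

\subsection{A local Fourier estimate}

The following lemma is a version of the local $U^2$-inverse theorem of~\cite{GT3} for functions with uniform majorants.

\begin{lemma}\label{localfourier}
Let $|\Gamma|\leq2R$ and $0\neq n'=O(1)$, and put $\mu_1:=\mu_{\Gamma,\lambda Z}$ and $\mu_2:=\mu_{\Gamma,\lambda Z^2}$. Let $f,g,F$ be real functions bounded in absolute value by uniform functions $M_1,M_2,M_3$, respectively. Then
\[
\Big|\sum_{s,m}\mu_1(s)\mu_2(m)f(s)g(s+n'm)F(m)\Big|^2\ll\sup|\widehat{\mu_2F}|+Z^{-c}.
\]
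\end{lemma}

\begin{proof}
By Lemma~\ref{kernel}(2), we may assume that $F$ is supported in $[-N,N]$. Let $v$ be the image of the signed measure $\mu_2F$ under $m\mapsto-n'm$, and let $\check v(h):=v(-h)$. Then $\sup|\widehat v|\leq\sup|\widehat{\mu_2F}|$ and $\|v\|_2^2\leq Z^{O(R^2)}/N$. By~\eqref{wiener}, $\|v\|_1\leq2$ and $\E M_1,\E M_2\leq2$, where in this proof $\E$ denotes integration against $\mu_1$. By~\eqref{mulip} and Lemma~\ref{kernel}(2),
\begin{equation}\label{tv}
\sum_h|v(h)|\,\|\mu_1-\mu_1(\cdot+h)\|_1\quad\text{is small.}
\end{equation}

We claim that $\E(M_i-1)(\phi*v)^2$ is negligible for $i=1,2$ and $|\phi|\leq D^{O(1)}$, and likewise with $\check v$ in place of $v$. Only the values of $\phi$ on $[-O(N),O(N)]$ matter, so we may assume that it is supported there. Then $\phi*v$ has Wiener norm at most $\|\phi\|_2\|v\|_2\leq Z^{O(R^2)}$, and the claim follows from~\eqref{wiener}.

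Let $G:=g*v$, so that the sum to be bounded is $\E fG$. Up to a negligible error, its square is at most $2\E M_1G^2$, and hence at most $2\E G^2$. We have $|G|\leq2+(M_2-1)*|v|$, and
\[
\E\big((M_2-1)*|v|\big)^2\leq\|\mu_1\|_\infty\sup|\widehat{M_2-1}|^2\|v\|_2^2
\]
is negligible. So, with $G':=G1_{|G|\leq3}$, the difference $\E G^2-\E GG'$ is negligible.

By~\eqref{tv}, $\E GG'$ differs from $\E g\,(G'*\check v)$ by a small amount. The Cauchy--Schwarz inequality and the claim bound the latter by $2\|\sqrt{\mu_1}\,(G'*\check v)\|_2$, up to a negligible error. Finally,
\[
\|\sqrt{\mu_1}-\sqrt{\mu_1}(\cdot+h)\|_2^2\leq\|\mu_1-\mu_1(\cdot+h)\|_1,
\]
so~\eqref{tv} shows that $\sqrt{\mu_1}\,(G'*\check v)$ is within a small $\ell^2$-distance of $(\sqrt{\mu_1}\,G')*\check v$. This last function has $\ell^2$-norm at most $3\sup|\widehat v|$.
\end{proof}

\subsection{Proof of Lemma~\ref{energy}}

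Throughout, $x$ and $\tx$ denote the columns of the cells $z$ and $\tz$. We abbreviate $\E_{x\in[N]}\nu_0(x)\sum_{z\in\cC_x\cap\cG}$ to $\int dz$. For $i=1,2,3$, put
\[
m_{x,i}(u):=m_i(x,u-a_ix)=\prod_{i'\in\{1,2,3\}\setminus\{i\}}\nu_{i'}\big(u+(a_{i'}-a_i)x\big)
\]
and $G_{z,i}(u):=h_i((x,u-a_ix),z)\,m_{x,i}(u)$.

\medskip\noindent\emph{Step 1: Duplicating the column.}
Substitute $w=x+t$, and write $u_i:=y+a_iw$ and $\omega_z(w,y):=\Phi_z(y)N\mu_z(w-x)$. Then
\[
\Lambda(h_1,h_2,h_3)=\E_{(w,y)\in Q}(SV)(w,y)\int\omega_z(w,y)\prod_{i=1}^3G_{z,i}(u_i)\,dz.
\]

Let $\Omega:=\int\omega_z\,dz$. We first show that
\begin{equation}\label{omega}
\E_Q(\Omega-2)_+^2\quad\text{is negligible.}
\end{equation}
Let $v\geq0$ be supported in $Q$, with rows $v_y:=v(\cdot,y)$. Then
\[
\E_Qv\Omega=\E_y\int\Phi_z(y)(\mu_z*v_y)(x)\,dz.
\]
By~\eqref{sup} and~\eqref{mixing}, replacing $\mu_z$ by $\mu_z*b'$ changes this by a negligible multiple of $(\E_Qv^2)^{1/2}$. By~\eqref{flat}, the new expression is at most $(1+2\ve)\|b*\nu_0\|_\infty\E_Qv$. This is at most $2\E_Qv$, by~\eqref{wiener}. Taking $v=(\Omega-2)_+$ proves~\eqref{omega}.

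Let $\mathbf P$ be the measure $N^{-2}Q(w,y)\,\omega_z\omega_{\tz}\,dz\,d\tz$ on quadruples $(z,\tz,w,y)$. Its total mass is $\E_Q\Omega^2\ll1$. Put $F_i:=\nu_iG_{z,i}G_{\tz,i}$. The Cauchy--Schwarz inequality with weight $V$ gives
\[
\delta^{12}\ll\int\nu_0(w)\prod_{i=1}^3F_i(u_i)\,d\mathbf P.
\]

We may delete the factor $\nu_0(w)$. To see this, fix $z$ and $\tz$, and expand the function $N^2\mu_z(w-x)\mu_{\tz}(w-\tx)$, which has Wiener norm $Z^{O(R^2)}$, into characters $e(\theta w)$. Each character is a function of $u_1$ times a function of $u_2$, and $y=u_1$. So Lemma~\ref{gvn} and~\eqref{sup} show that the error is a negligible multiple of $\pi_z\pi_{\tz}$. Thus
\begin{equation}\label{doubled}
\delta^{12}\ll\int\prod_{i=1}^3F_i(u_i)\,d\mathbf P.
\end{equation}

\medskip\noindent\emph{Step 2: Finding a frequency.}
Write $\{1,2,3\}=\{i,i',j\}$. Let $\mu_1$ and $\mu_2$ be as in Lemma~\ref{localfourier}, with $\Gamma=\Gamma_z\cup\Gamma_{\tz}$. Given $z$ and $\tz$, choose $s$ and $m$ independently with these laws, and translate $(w,y)$ by
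\[
s(1,-a_j)+(a_{i'}-a_j)m(1,-a_i).
\]

This changes $\mathbf P$ by a small amount in total variation. Indeed, by~\eqref{lip} and~\eqref{mulip}, the translation changes $\log(\omega_z\omega_{\tz})$ by $O(\lambda(d_\Gamma(s)+d_\Gamma(m)))$, which is controlled by Lemma~\ref{kernel}(2). The translation has length at most $Z^{-1/2}N$ except with small probability. Finally, by~\eqref{omega}, the points within $Z^{-1/2}N$ of the boundary of $Q$ have small $\mathbf P$-mass.

Put $n:=(a_j-a_i)(a_{i'}-a_j)$ and $n':=a_{i'}-a_i$. The translation sends $(u_i,u_{i'},u_j)$ to
\[
\big(u_i+(a_i-a_j)s,\ \ u_{i'}+(a_{i'}-a_j)(s+n'm),\ \ u_j+nm\big).
\]
We have $|F_l|\leq\nu_lm_{x,l}m_{\tx,l}$ for each $l$. By Corollary~\ref{uniform}, these majorants are uniform outside a negligible proportion of pairs $(x,\tx)$, and such pairs have negligible $\mathbf P$-mass. So~\eqref{doubled}, Lemma~\ref{localfourier}, and the Cauchy--Schwarz inequality give
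\begin{equation}\label{freq}
\delta^{24}\ll\int\mathcal F(z,\tz,u_j)\,d\mathbf P,\qquad\mathcal F(z,\tz,u):=\sup_\theta\Big|\sum_m\mu_2(m)F_j(u+nm)e(\theta m)\Big|.
\end{equation}

\medskip\noindent\emph{Step 3: Simplifying the measure.}
Let $B:=b*b$, and define a measure on triples $(z,\tz,u)$ by
\[
\mathbf R:=1_{[N]}(u-a_jx)\,\Phi_z(u-a_jx)\,\Phi_{\tz}(u-a_j\tx)\,B(x-\tx)\,dz\,d\tz,
\]
with counting measure in $u$. We claim that the image of $\mathbf P$ under $(z,\tz,w,y)\mapsto(z,\tz,u_j)$ is at most $32\mathbf R$ plus a measure of small mass.

Discard the part of $\mathbf P$ on which $d_{\Gamma_z}(w-x)$ or $d_{\Gamma_{\tz}}(w-\tx)$ exceeds $Z/(2|a_j|+2)\lambda$, and the part on which $y$ is within $N/Z$ of an end of $[N]$. These parts have small mass, by Lemma~\ref{kernel}(2) and~\eqref{omega}. On what remains, $u_j-a_jx=y+a_j(w-x)$ lies in $[N]$, and~\eqref{lip} gives
\[
\Phi_z(y)\leq2\Phi_z(u_j-a_jx),\qquad\Phi_{\tz}(y)\leq2\Phi_{\tz}(u_j-a_j\tx).
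\]
Summing over $w$ with $u_j$ fixed produces the factor $(\mu_z*\mu_{\tz})(x-\tx)$. By~\eqref{flat},
\[
\mu_z*b'*\mu_{\tz}\leq2\,b*\mu_{\tz}\leq4\,b*b'*\mu_{\tz}\leq8B.
\]
The error from replacing $\mu_z$ by $\mu_z*b'$ has negligible mass, by~\eqref{sup} and by~\eqref{mixing} with $v=\mu_{\tz}$. This proves the claim.

Since $\mathcal F\leq D^{O(1)}$, \eqref{freq} holds with $\mathbf R$ in place of $\mathbf P$. So there are functions $\theta$ and $\chi$ of $(z,\tz,u_0)$, with $|\chi|\leq1$, such that
\begin{equation}\label{phase}
\delta^{24}\ll\int\sum_m\mu_2(m)\re\big(\chi e(\theta m)\big)F_j(u_0+nm)\,d\mathbf R(z,\tz,u_0).
\end{equation}
We set $\chi=0$ unless $z,\tz\in\cG$ and $u_0-a_jx\in[N]$.

\medskip\noindent\emph{Step 4: Densification.}
Write $u:=u_0+nm$, $p:=(x,u-a_jx)$, and $\tilde p:=(\tx,u-a_j\tx)$, and abbreviate $m_{x,j}$ to $m_x$. Then
\[
F_j(u)=\nu_j(u)\,m_x(u)(S(p)-\sigma_z)\,m_{\tx}(u)(S(\tilde p)-\sigma_{\tz}).
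\]
Split the last factor into its two terms, and keep the one that contributes more to~\eqref{phase}. After absorbing $-\sigma_{\tz}$ into $\chi$ if necessary, we may replace this factor by $g(\tilde p)$, where $g$ is $S$ or $1$. By~\eqref{lip} and Lemma~\ref{kernel}(2), we may also replace $\Phi_z(u_0-a_jx)$ by $Q(p)\Phi_z(u-a_jx)$, with a small error. We obtain
\begin{equation}\label{sparse}
\delta^{24}\ll\E_{\tx\in[N]}\nu_0(\tx)\,\frac1N\sum_{u\in\ell_j(Q)}\nu_j(u)m_{\tx}(u)g(\tilde p)H_{\tx}(u),
\end{equation}
where
\begin{align*}
H_{\tx}(u)&:=\sum_{x\in[N]}\nu_0(x)B(x-\tx)Q(p)m_x(u)\sum_{z\in\cC_x}\Phi_z(u-a_jx)(S(p)-\sigma_z)\phi_{z,\tx}(u),\\
\phi_{z,\tx}(u)&:=\sum_{\tz\in\cC_{\tx}}\sum_m\mu_2(m)\Phi_{\tz}(u-nm-a_j\tx)\re\big(\chi e(\theta m)\big).
\end{align*}
In the last line, $\chi$ and $\theta$ are evaluated at $(z,\tz,u-nm)$.

We record three facts. First, $|\phi_{z,\tx}|\leq2$, by~\eqref{lip} and Lemma~\ref{kernel}(2). Second, $\phi_{z,\tx}$ has Wiener norm $Z^{O(R^2)}$. Indeed, it is a sum over $\tz$ and over $N$ values of $u_0$ of translated, dilated, and modulated copies of $\mu_2$, with coefficients at most $\Phi_{\tz}(u_0-a_j\tx)$. Third, $|H_{\tx}(u)|\leq4$ outside a negligible proportion of $u$, and $|H_{\tx}|\leq D^{O(1)}$ everywhere. This follows from~\eqref{wiener} and Corollary~\ref{uniform}(1), applied to the function $x\mapsto\nu_0(x)m_x(u)$.

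The total mass of the weight $\nu_0(\tx)\nu_j(u)m_{\tx}(u)$ in~\eqref{sparse} is $O(1)$, by Lemma~\ref{gvn}. The Cauchy--Schwarz inequality therefore gives
\[
\delta^{48}\ll\E_{\tx}\nu_0(\tx)\,\frac1N\sum_u\nu_j(u)m_{\tx}(u)H_{\tx}(u)^2.
\]
Now $m_{\tx}$ can be deleted. To see this, expand the square and fix the two cells $z,z'$ that appear. The sum over $u$ contains $m_{\tx}(u)$, the function $\phi_{z,\tx}\phi_{z',\tx}$ of Wiener norm $Z^{O(R^2)}$, and a function of $u$ that does not depend on $\tx$ and is at most $Z^{O(R^2)}\pi_z\pi_{z'}$. The coefficients $\nu_0$ and $NB$ are at most $Z^{O(R^2)}$. So Corollary~\ref{uniform}(2) shows that replacing $m_{\tx}$ by $1$ causes a negligible error.

By the third fact, we may then replace $H_{\tx}^2$ by $|H_{\tx}|$, losing a constant factor. Let $\varsigma_{\tx}(u)\in\{\pm1\}$ be the sign of $H_{\tx}(u)$. Since $\nu_0(x)\nu_j(u)m_x(u)=V(p)$, we have shown that
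\begin{equation}\label{dense}
\delta^{48}\ll\E_{p=(x,y)\in Q}V(p)\sum_{\tx\in[N]}\nu_0(\tx)B(x-\tx)\varsigma_{\tx}(u)\sum_{z\in\cC_x}\Phi_z(y)(S(p)-\sigma_z)\phi_{z,\tx}(u),
\end{equation}
where $u=\ell_j(p)$. By~\eqref{wiener}, $B*\nu_0$ differs negligibly from $1$. So the quantity multiplying $V(p)$ is $O(1)$, and Lemma~\ref{models} allows us to replace $V$ by $T/\tau$.

\medskip\noindent\emph{Step 5: The new state.}
Give each column $\tx\notin[N]$ a single cell, with $\Phi=1$, $\Gamma=\emptyset$, $\chi=0$, and $\varsigma_{\tx}=1$. Choose $(p,z)$ as in the definition of $\cE$, and put $u=\ell_j(p)$. Then choose the following, in order:
\begin{itemize}
\item a pair $\xi=(\tx,\tz)$, with probability
\[
L_\xi(p):=\frac{\nu_0(\tx)B(x-\tx)}{(B*\nu_0)(x)}\,\Phi_{\tz}(u-a_j\tx);
\]
\item an integer $m$ with law $\mu_2$, which determines $u_0:=u-nm$;
\item a sign $\zeta=\pm1$ with mean $\frac12\re(\chi e(\theta m))$, where $\chi$ and $\theta$ are evaluated at $(z,\tz,u_0)$.
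\end{itemize}
Replacing $\Phi_{\tz}(u-nm-a_j\tx)$ by $\Phi_{\tz}(u-a_j\tx)$ in~\eqref{dense} causes a small error. Hence
\[
\E(S(p)-\sigma_z)\varsigma_{\tx}(u)\zeta\geq\gamma
\]
for some $\gamma\asymp\delta^{48}$. With $f:=\sigma_z+\gamma\varsigma_{\tx}(u)\zeta$, this gives
\begin{equation}\label{gain}
\E(2S(p)f-f^2)\geq\cE+\gamma^2.
\end{equation}

For each $\xi$, Dirichlet's theorem gives $q_0\leq N^{1/2}$ with $\|q_0\|_{\Gamma_{\tz}}\leq N^{-2\kappa}$. Tile $Q$ by subgrids of step $q:=|n|q_0$ and side $M:=\lceil N^\kappa\rceil$, leaving as singletons only points within $N^{2/3}$ of the boundary. Let $Q'$ be the tile containing $p$, and call the triple $(\xi,Q',\varsigma_{\tx}(u))$ the \emph{outcome}.

Each outcome with $Q'$ of side $M$ defines a state on $Q'$, as follows. Intersect $A_j$ with the observed level set of $\varsigma_{\tx}$, let $T'\subset T\cap Q'$ be the resulting set, and replace $S$ by $S\cap T'$. The cells in column $x$ are the triples $(z,u_0,\zeta)$, with functions
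\[
y\mapsto\Phi_z(y)\,1_{n\mid u-u_0}\,\mu_2(m)\Big(\frac12+\frac\zeta4\re\big(\chi e(\theta m)\big)\Big),\qquad u=y+a_jx,\quad m=\frac{u-u_0}n,
\]
and frequencies $q_0(\Gamma_z\cup\{\theta\})$. These functions sum to $1$.

We check~\eqref{lip}. Translating $y$ by $qt$ preserves the condition $n\mid u-u_0$, and translates $m$ by $\pm q_0t$. Since $\|q_0t\|_{\Gamma_{\tz}}\leq|t|/M$, the logarithm of a nonzero function above changes by
\[
O\Big(\lambda Z^2\Big(\frac{|t|}M+\|t\|_{q_0(\Gamma_z\cup\{\theta\})}\Big)\Big).
\]
As $\lambda Z^2=Z^{4k+4}$, we do have a state of order $k+1$.

It remains to choose an outcome. By~\eqref{lip} and~\eqref{mulip}, the maximum and minimum of $L_\xi$ on a tile agree up to a factor $1+O(\eta)$. Replace $L_\xi$ on each tile by its minimum, and discard the singleton tiles. This removes a negligible amount of probability. Conditional on an outcome, the pair $(p,(z,u_0,\zeta))$ now has exactly the law associated with the new state.

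Given the outcome, $f$ is a function of the new cell. So the conditional mean of $2S(p)f-f^2$ is at most the new energy $\cE'$. By~\eqref{gain}, the integral of $\cE'$ over the outcomes is at least $\cE+\gamma^2/2$. The outcomes with $\tau'<\ve\tau$ have total probability at most
\[
\sum_\xi\sum_{Q'}2\,\frac{\ve\tau|Q'|}{|T|}\min_{Q'}L_\xi\leq2\ve,
\]
because $\sum_\xi L_\xi=1$. Since $\ve=\delta^{100}$ and $\gamma^2\asymp\delta^{96}$, some outcome has $\tau'\geq\ve\tau$ and $\cE'\geq\cE+\gamma^2/4$. Its potential is at least
\[
\Psi+\gamma^2/4-\delta^{100}\log(1/\ve)-O(\delta^{103})\geq\Psi+\delta^{97}.
\]
This completes the proof of Lemma~\ref{energy}.\qed

\section{The increment argument}\label{iteration}

We first combine the preceding lemmas.

\begin{lemma}\label{increment}
Given a regular admissible state, there is a state of side at least $N^\kappa$ that has either the same order and potential at least $\Psi+\delta^{601}$, or order $k+1$ and potential at least $\Psi+\delta^{97}$.
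\end{lemma}

\begin{proof}
We may assume the second alternative of Lemma~\ref{volume}. Since $S$ is free, only $t=0$ contributes to $\Lambda(S,S,S)$, which is therefore at most $Z^{O(R^2)}/N$. We have
\[
\Lambda(S,S,S)=\Lambda(S,\sigma,\sigma)+\Lambda(S,S-\sigma,S)+\Lambda(S,\sigma,S-\sigma).
\]
By Lemma~\ref{lower}, one of the last two terms has absolute value at least $\delta^6/300$. Now apply Lemma~\ref{energy}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{general}]
Let $S\subset[N]^2$ be free, with density at least $\delta$, and suppose that
\begin{equation}\label{large}
\log\log N\geq\delta^{-1300-C_0}.
\end{equation}
Start from the state of order $0$ with every $A_i=\Z$ and one cell in each column. It has $\tau=1$, $\cV=0$, and $\Psi\geq\delta^2$. Apply Lemmas~\ref{regularize} and~\ref{increment} alternately.

Each round raises the potential by at least $\delta^{601}/2$, and by at least $\delta^{97}/2$ if it raises the order. The potential thus stays in $[\delta^2/2,1]$, and the order stays below $R$. During the first $\lceil2\delta^{-601}\rceil$ rounds, the side remains at least $N^{\kappa^{\delta^{-1200}}}$. By~\eqref{large}, this is large enough for both lemmas to apply every time. But after these rounds the potential exceeds $1$, which is impossible. So~\eqref{large} fails, and every free subset of $[N]^2$ has density $\ll(\log\log N)^{-c}$, with $c>0$ absolute.

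Now let $X=\{v_0,v_1,v_2,v_3\}$, with $v_1,v_2,v_3$ collinear. Write $v_j-v_1=a_jv$ for $j=1,2,3$, where $v\in\Z^d$ and $a_j\in\Z$. Suppose that $S\subset[N]^d$ has density $\rho$ and contains no $a+tX$ with $t>0$. For some $w$, the set $S':=S\cap(w-S)$ has density at least $2^{-d}\rho^2$. Being symmetric, it contains no $a+tX$ with $t\neq0$. For each $w'\in\Z^d$, the set
\[
\{(x,y)\in[N]^2:w'+x(v_0-v_1)+yv\in S'\}
\]
is therefore free. Averaging over $w'$ in a cube of side $O_X(N)$, we find one such set of density $\gg_X\rho^2$. Hence $\rho\ll_X(\log\log N)^{-c/2}$. This proves Theorem~\ref{general}, of which Theorem~\ref{main} is a special case.
\end{proof}

\end{document}
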